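\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}\DeclareMathOperator{\qdet}{qdet}
\DeclareMathOperator{\erf}{erf}\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathbb F}\newcommand{\D}{\mathbb D}\newcommand{\E}{\mathbf E}
\newcommand{\cA}{\mathcal A}\newcommand{\cH}{\mathcal H}\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}\newcommand{\cS}{\mathcal S}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cM}{\mathcal M}\newcommand{\cL}{\mathcal L}\newcommand{\cR}{\mathcal R}
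\newcommand{\cG}{\mathcal G}\newcommand{\cW}{\mathcal W}\newcommand{\cN}{\mathcal N}
\newcommand{\ba}{\mathbf a}\newcommand{\bp}{\mathbf p}
\newcommand{\sC}{\mathsf C}\newcommand{\sB}{\mathsf B}\newcommand{\Gin}{\mathrm{Gin}}

\begin{document}
\title{Bulk universality for invariant ensembles of real and quaternion non-Hermitian matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider non-Hermitian random matrices built from Haar orthogonal or Haar symplectic matrices and bounded deterministic matrices. Examples are truncations of an arbitrary matrix in a random basis, sums $A+UBU^*$ and bi-invariant ensembles. We prove that at every regular point of the bulk the unfolded eigenvalues converge to one of the three Ginibre point processes. On the real line the limit is the Pfaffian process of the real or the quaternion Ginibre ensemble, according to the symmetry class. Off the real line it is the determinantal process of the complex ensemble. For real matrices it follows that the density of real eigenvalues is proportional to the square root of the density of complex ones. No formula for the joint density of eigenvalues is used.
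\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the local eigenvalue statistics of non-Hermitian random matrices that have real or quaternion entries and an invariant distribution.

The benchmark is set by the three Gaussian ensembles of Ginibre \cite{Gin}. Write quaternion matrices as complex matrices of twice the size, let $N$ be the complex size, and scale so that the eigenvalues fill the unit disk. Magnify the spectrum by $\sqrt N$ around a point $z_0$ inside the disk. As $N\to\infty$ the eigenvalues converge in distribution to one of three point processes. If $z_0$ is not real, all three ensembles give the process $\Gin_\C$ with correlation functions \cite{Gin,BS,AKMP}
\begin{equation}\label{ginC}
R_k(\zeta_1,\dots,\zeta_k)=\det\big[\pi^{-1}e^{\zeta_i\bar\zeta_j-|\zeta_i|^2/2-|\zeta_j|^2/2}\big]_{i,j=1}^k .
\end{equation}
If $z_0$ is real, the symmetry class matters. The quaternion ensemble gives a process $\Gin_\HH$ of conjugate pairs \cite{Kan,ABK,BE}. Its points in the upper half-plane have correlation functions
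\begin{equation}\label{ginH}
R_k=\prod_{j=1}^k(\bar\zeta_j-\zeta_j)e^{-2(\Im\zeta_j)^2}\,
\Pf\Big[\frac1{\sqrt{2\pi}}\erf\frac{u_a-u_b}{\sqrt2}\Big]_{a,b=1}^{2k},
\end{equation}
where $u=(\zeta_1,\bar\zeta_1,\dots,\zeta_k,\bar\zeta_k)$. The real ensemble gives a Pfaffian process $\Gin_\R$ which has, besides conjugate pairs, real points of density $1/\sqrt{2\pi}$ \cite{FN,BS}. The three kernels are locally bounded, so by Hadamard's inequality each process is determined by its moments.

There are two natural ways to leave the Gaussian case. The first keeps the entries independent. Universality was proved there by Tao and Vu \cite{TV} under moment matching. The matching was removed by Maltsev and Osman \cite{MO} for complex matrices, and by Dubova and Yang \cite{DY} and Osman \cite{Os} for real ones.

The second way keeps the invariance. Khoruzhenko and Lysychkin \cite{KL} drew attention to how little is known here, especially for quaternion matrices. They obtained \eqref{ginC} for truncations of Haar symplectic matrices and, for truncations of proportional size, left the neighbourhood of the real line open. Local limits are also known for truncated orthogonal matrices \cite{KSZ}, for spherical ensembles \cite{FM,BF} and for products of quaternion Gaussian matrices \cite{AAL}. Each of these results starts from an explicit joint density of eigenvalues and its skew-orthogonal polynomials.

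A general invariant ensemble has no such formula, and the results known to us concern larger scales. They include the single ring theorem \cite{GKZ,RV}, predictions for the density and the boundary of the spectrum of $A+UBU^*$ \cite{JN,BP}, and pseudospectral bounds for random truncations \cite{Sh}. For real matrices, Tarnowski \cite{Tar} argued that the density of real eigenvalues is proportional to the square root of the complex density.

We prove bulk universality, on and off the real line, for a general class of orthogonally and symplectically invariant models. Several ingredients come from earlier work. Correlation functions are reduced to averages of determinants by a Kac--Rice formula, in the tradition of \cite{EKS,MO,Os,Fy}. The result splits into an integral over a positive cone, an integral over a compact space and a finite determinant, and their Gaussian factors cancel. The same pattern occurs for complex Gaussian band matrices in Han's paper \cite{Han}. Group averages are computed by Zirnbauer's colour--flavour transformation \cite{Z1,Z2}, applied to determinants as in \cite{FK}. Geodesic convexity is borrowed from operator scaling and from formulas for Fuglede--Kadison determinants \cite{Gur,MS,Kar}. The sign variables that we use for real eigenvalues are those of Tribe and Zaboronski \cite{TZ}. The main new steps are global bounds on the two integrals, valid for arbitrary deterministic coefficients, and an argument that recovers the real point process from local signed correlations alone.

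\section{Main results}\label{S:main}

Let $\F$ be $\R$ or $\HH$. In the real case put $\theta=1$ and $J=I_N$. In the quaternion case $N$ is even, $\theta=-1$ and $J=I_{N/2}\otimes\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. For a complex matrix $X$ made of $N\times N$ blocks put $X^c=J\bar XJ^{-1}$, blockwise, and call $X$ an $\F$-matrix if $X^c=X$. The unitary $N\times N$ $\F$-matrices form the group $G_N=O(N)$ or $Sp(N)$.

We write $X^*$ for the adjoint, $\tr$ for the trace divided by $N$, and $\|X\|_2^2=\tr X^*X$. A matrix $X$ of fixed size acts as $X\otimes I_N$, so for it $\tr$ and $\|\cdot\|_2$ are the usual trace and Hilbert--Schmidt norm.

Fix $d=d_1+\dots+d_s$. Let $U=\bigoplus_iI_{d_i}\otimes U_i$, where the $U_i$ are independent Haar elements of $G_N$, and let $\cA_d=\bigoplus_iM_{d_i}(\C)$. We study the zeros of
\begin{equation}\label{f}
f(z)=\det\big(L(z)-UR(z)\big),
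\end{equation}
where $L(z)$ and $R(z)$ are affine in $z$ and their coefficients are deterministic $\F$-matrices of size $dN$. We call $K(z)=\binom{L(z)}{R(z)}$ the pencil and write $K'$ for its derivative. We assume that $f\not\equiv0$ almost surely.

Up to a constant factor, the characteristic polynomial of any non-constant real polynomial in invariant matrices $U_iA_iU_i^*$ or $U_iA_iU_j$ has the form \eqref{f}. To see this, introduce an unknown vector for each occurrence of a Haar factor and use the eigenvalue equation to eliminate one of them.

\subsection{Regular points}
For positive definite $P,Q\in\cA_d$ put
\[
\cS(P,Q;z)=\tr\log\big(L(z)^*PL(z)+R(z)^*QR(z)\big)-\tr\log(P+Q).
\]
We call $z_0$ \emph{$\kappa$-regular} if the following hold.
\begin{itemize}
\item[(R1)] $\cS(\cdot\,;z_0)$ has a critical point $(P,Q)$, real if $z_0$ is real. The operator norms of $K(z_0)$, $K'$, $P^{\pm1}$, $Q^{\pm1}$ and $\cM_0^{-1}$ are at most $\kappa$, where $\cM_0=L(z_0)^*PL(z_0)+R(z_0)^*QR(z_0)$.
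\item[(R2)] For $z\in\{z_0,\bar z_0\}$ and $X\in\cA_d$,
\[
\|L(z)^*XL(z_0)-R(z)^*XR(z_0)\|_2\ge\kappa^{-1}\|X\|_2 .
\]
\item[(R3)] For all traceless $X\in\cA_d$, all $x\in\C$ and all matrices $Y$ of size $dN$,
\[
\|XK(z_0)+xK'-K(z_0)Y\|_2\ge\kappa^{-1}(\|X\|_2+|x|).
\]
If $z_0\notin\R$, then also $\|XK(z_0)-K(\bar z_0)Y\|_2\ge\kappa^{-1}\|X\|_2$ for all $X\in\cA_d$.
\end{itemize}
Condition (R1) places $z_0$ in the bulk. The other two are linear conditions which exclude hidden symmetries. Condition (R2) fails when the pencil conserves a form, as for Hermitian or unitary matrices, and (R3) fails when the pencil is reducible. A non-real regular point is at a distance from $\R$ that is bounded below in terms of $\kappa$.

By Lemma \ref{hess} the critical point, taken up to a scalar factor, continues smoothly to $z$ near $z_0$. Let $\phi(z)$ be the critical value and put
\[
\sigma=\partial_z\partial_{\bar z}\phi(z_0).
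\]
The same lemma shows that $\sigma$ is bounded above and away from zero.

\subsection{Universality on and off the real line}
Put $\D=\F$ if $z_0$ is real and $\D=\C$ otherwise. The pencil and $z_0$ may depend on $N$, while $d$ and $\kappa$ are fixed. Our main result, Theorem \ref{main}, is that at $\kappa$-regular points the zeros $z_j$ of $f$ satisfy
\begin{equation}\label{limit}
\xi_N:=\sum_j\delta_{\sqrt{N\sigma}\,(z_j-z_0)}\ \longrightarrow\ \Gin_\D
\end{equation}
in distribution and with all moments. For $\D=\C$ and $\D=\HH$ the correlation functions converge locally uniformly to \eqref{ginC} and \eqref{ginH}. Thus the model enters only through the density $\varrho=N\sigma/\pi$.

For $\F=\R$ the theorem gives the square root law of \cite{Tar} in the bulk. If a branch of critical points makes each point of a fixed interval $I\subset\R$ $\kappa$-regular, then
\begin{equation}\label{sqrt}
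\E\,\#\{\text{real zeros in }I\}=(1+o(1))\int_I\sqrt{\varrho(x)/2}\;dx .
\end{equation}

\subsection{Truncations, sums and the single ring}\label{S:ex}
In Theorem \ref{examples} we check regularity for three families. All matrices below are $N\times N$ $\F$-matrices of bounded norm. The point $z_0$ is bounded and is either real or bounded away from $\R$. We call matrices $Y_i$ \emph{independent} if $\|\sum c_iY_i\|_2\ge c\max|c_i|$ with $c>0$ not depending on $N$. The parameters $b,b_i\in\C$ and $\eta,\eta_i>0$ must be bounded, with $\eta,\eta_i$ bounded away from zero and $b,b_i$ real if $z_0$ is real.

(a) \emph{Truncations.} Take the corner of size $\alpha N$ of $U^*XU$, with $\alpha$ bounded away from $0$ and $1$. Assume that $1,X,X^*$ are independent. This only rules out matrices close to $c_1+c_2H$ with $H$ Hermitian. Then $z_0$ is regular as soon as
\begin{equation}\label{trunc}
\tr(X-z_0)H=0,\qquad(|z_0-b|^2+\eta^2)\tr H=1-\alpha,\qquad H=(|X-b|^2+\eta^2)^{-1},
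\end{equation}
has a solution $(b,\eta)$. Here $|Y|^2=Y^*Y$. For unitary $X$ with asymptotically uniform eigenangles this covers the disk $|z_0|^2<\alpha$, and $\sigma\to(1-\alpha)(1-|z_0|^2)^{-2}$. The model of \cite{KL} is this special case.

(b) \emph{Sums.} Take $A+UBU^*$. Assume that $1,B,B^2$ are independent, and that $1,B,B^*,B^*B$ are independent. Then $z_0$ is regular as soon as the function
\begin{equation}\label{sum}
\tr\log(|A-b_1|^2+\eta_1^2)+\tr\log(|B-b_2|^2+\eta_2^2)-\log\big(|b_1+b_2-z_0|^2+(\eta_1+\eta_2)^2\big)
\end{equation}
has a critical point $(b_1,\eta_1,b_2,\eta_2)$.

(c) \emph{Bi-invariant ensembles.} Take $UA$, where the singular value distribution of $A$ converges to a law $\nu$. Every fixed $z_0$ in the open ring
\begin{equation}\label{ring}
\Big(\int t^{-2}d\nu\Big)^{-1}<|z_0|^2<\int t^2d\nu
\end{equation}
is regular.

Random $X$, $A$ and $B$ independent of $U$ are handled by conditioning. For instance, (c) covers products of a fixed number of real or quaternion Gaussian matrices. We do not treat spectral edges, weak non-unitarity, or points with $N^{-1/2}\ll|\Im z_0|\ll1$.

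Section \ref{S:alg} sets up the algebra and computes averages of determinants. Section \ref{S:fin} gives an exact formula for the correlation functions, and Section \ref{S:inf} finds its limit. The examples are checked in Section \ref{S:last}.

\section{Real and quaternion structures}\label{S:alg}

\subsection{Normalisation and replicas}
Let $z_0$ be regular. Replace the pencil by $(P+Q)^{1/2}K(z_0+z)\cM_0^{-1/2}$. This moves $z_0$ to the origin and multiplies $f$ by a positive constant. The new critical point has $P+Q=1$ and $\cM_0=1$.

Fix $k\ge1$ and put $p=2k$, $m=pd$, $m_i=pd_i$ and $\cW=\C^N\otimes\C^d\otimes\C^p$. Apply the rule
\[
X\mapsto(X\otimes I_k)\oplus(X^c\otimes I_k)
\]
to $L(0),R(0),L',R'$ and to the critical point. In Sections \ref{S:alg}--\ref{S:inf} the symbols $L,R,L',R'$, $K=\binom LR$, $K'$ and $\bp_0=(P_0,Q_0)$ denote these replicated operators.

Put $\cA=\cA_d\otimes M_p(\C)$. Let $\cZ\subset\cA$ be $M_p(\C)$ if $z_0$ is real and $M_k(\C)\oplus M_k(\C)$ otherwise, and let $q=\dim\cZ$. The algebra $\cZ$ commutes with all replicated operators. For $X\in\cZ$ put $K(X)=K+K'X$. Let $S\mapsto S_\cZ$ be the orthogonal projection of $\cA$ onto $\cZ$, and let $\cA^0$ be its kernel. This projection preserves positivity and commutes with multiplication by $\cZ$.

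A pair $\ba=(A,B)\in\cA^2$ acts on $\cW\oplus\cW$ as $\diag(A,B)$. Put $\Phi(\ba)=K^*\ba K$ and $\Psi(S)=\Phi(S,-S)$. Read block by block, regularity says that
\begin{gather}
P_0+Q_0=1,\qquad\Phi(\bp_0)=1,\qquad\tr\Phi(\ba)=\tr(A+B),\label{crit}\\
\|\Psi(S)\|_2\ge c\|S\|_2,\qquad\inf_Y\|SK+K'X-KY\|_2\ge c(\|S-S_\cZ\|_2+\|X\|_2)\label{nondeg}
\end{gather}
for $S\in\cA$ and $X\in\cZ$. Constants $c,C>0$ and all error terms depend only on $\kappa,d,k$ and the size of the window under observation.

Let $\omega_\pm=\left(\begin{smallmatrix}0&I_k\\\pm I_k&0\end{smallmatrix}\right)$ and define antiunitary maps of $\cW$ by $\sC_\pm V=(J\otimes I_d\otimes\omega_{\pm\theta})\bar V$. Then $\sC_\pm^2=\pm1$, and $\sC_-=\varepsilon\sC_+$ with $\varepsilon=\diag(I_k,-I_k)\in\cZ$. Both maps commute with $U$ and with the replicated operators. We use the following spaces.
\begin{itemize}
\item $\cW_\R$ is the space of vectors fixed by $\sC_+$. Its real dimension is $Nm$.
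\item $\cT$ consists of the elements of $\cZ$ commuting with $\sC_+$. It is isomorphic to $M_{2k}(\R)$, $M_k(\HH)$ or $M_k(\C)$ for $\D=\R,\HH,\C$.
\item $\cH_\pm$ consists of the Hermitian elements of $\cA$ commuting with $\sC_\pm$. Its dimension is $n_\pm=\sum m_i(m_i\pm\theta)/2$. Put $\cH_\pm^0=\cH_\pm\cap\cA^0$ and $q_\pm=\dim(\cH_\pm\cap\cZ)$.
\end{itemize}
The symbol $\Tr$ is reserved for the trace of $p\times p$ matrices. Measures on subsets of $\cA$ come from $\|\cdot\|_2$. Measures on subsets of $\cZ$ come from $\Tr X^*X=d^{-1}\|X\|_2^2$.

\subsection{Averages of determinants}
Let $\Omega=J\otimes I_d\otimes\omega_{-\theta}$. The dual of an operator is $X^\sharp=\Omega X^T\Omega^{-1}=\sC_-X^*\sC_-^{-1}$. For self-dual $X$, the quaternion determinant $\qdet X$ is the Pfaffian of $\Omega^{-1}X$, normalised by $\qdet1=1$ \cite{Dy}. It satisfies
\[
(\qdet X)^2=\det X,\qquad\qdet(Y^\sharp XY)=\det Y\,\qdet X,
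\]
and it is non-negative for $X\ge0$. The same definitions apply on any $\sC_-$-invariant subspace.

Let $\Sigma$ be the manifold of self-dual unitary elements of $\cA$, and let $\Sigma_0=\Sigma\cap\cZ$. Each $W\in\Sigma$ equals $w^\sharp w$ for a unitary $w\in\cA$, which can be taken in $\cZ$ if $W\in\Sigma_0$. We write $X_w=wXw^{-1}$.

\begin{lemma}\label{dual}
Let $\cL,\cR$ be operators on $\bigoplus_i\C^{N_i}\otimes\C^{m_i}$ with $N_i=N-O(1)$, and let $U$ be Haar distributed on $\prod G_{N_i}$. Then
\[
\E\det(\cL-U\cR)=c_N\int_\Sigma dW\int d\Pi\ \qdet\big(\cL_w^\sharp\Pi\cL_w+\cR_w^\sharp(1-\Pi)\cR_w\big),
\]
where $\Pi$ runs over $\{\Pi\in\cH_-:0<\Pi<1\}$, $w^\sharp w=W$, and $c_N\sim(N/4\pi)^{n_-}$.
\end{lemma}

\begin{proof}
The transformation below is applied to each $U_i$ separately and all Jacobians factorise, so we write the proof for one block. For Grassmann vectors $\psi,\psi'$, the fermionic colour--flavour transformation for $O(N)$ and $Sp(N)$ \cite{Z1,Z2} states that
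\[
\E\,e^{\psi'^TU\psi}=\int\exp\big(\tfrac12\psi'^Ty\Omega\psi'-\tfrac12\psi^T\bar y\Omega\psi\big)d\mu(y).
\]
Here $y$ runs over self-dual $m\times m$ matrices and $\mu$ is the probability measure proportional to $\det(1+y^*y)^{-N/2-m+\theta}dy$. Write the determinant as a Berezin integral and integrate out $\psi'$ and then $\psi$. This gives
\[
\E\det(\cL-U\cR)=\int\qdet(y)\,\qdet(\cL^\sharp y^{-1}\cL+\cR^\sharp y^*\cR)\,d\mu(y),
\]
the overall sign being fixed by the case $\cR=0$.

Use the polar decomposition $y^*=w^\sharp Dw$ with $D\in\cH_-$ positive, and put $t=D^2$. For $w=e^{iS/2}$ with small $S\in\cH_-$ we have $\delta y^*=\delta D+\frac i2(SD+DS)$ and $\delta t=D\,\delta D+\delta D\,D$. Hence $dy=2^{-n_-}dW\,dt$. The integrand becomes
\[
\det t^{N/4}\qdet(\cL_w^\sharp t^{-1/2}\cL_w+\cR_w^\sharp t^{1/2}\cR_w),
\]
and we may regard $w$ as Haar distributed on $U(m)$.

This expression is holomorphic in $w\in GL_m(\C)$, so its Haar integral is unchanged under $w\mapsto(t^{-1/2}+t^{1/2})^{-1/2}w$. The substitution produces the stated integrand with $\Pi=(1+t)^{-1}$, times $\det(1+t)^{N/2}$. Since $d\Pi=\det(1+t)^{-m+\theta}dt$, the formula follows.

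Taking $\cL=1$ and $\cR=0$ gives
\[
c_N^{-1}=\vol\Sigma\int\det\Pi^{N/2}d\Pi\sim(2/N)^{n_-}\vol\Sigma\int_{t>0}e^{-\tr t}dt.
\]
Computing $\int e^{-\tr y^*y}dy=\pi^{n_-}$ in the polar coordinates shows that $\vol\Sigma\int_{t>0}e^{-\tr t}dt=(2\pi)^{n_-}$.
\end{proof}

\section{Eigenvalue correlation functions at finite matrix dimension}\label{S:fin}

A \emph{cluster} is a set of $p$ zeros of the original function $f$ that is closed under conjugation. For real $z_0$ its points lie near $z_0$. For non-real $z_0$ it consists of $k$ zeros near $z_0$ and their conjugates. Measuring the zeros from $z_0$, or from $\bar z_0$, we identify a cluster with the spectrum of an element of $\cT$. A cluster with real points $x_1,\dots,x_{2a}$ is given the sign
\[
\epsilon=(-1)^a\prod_{j=1}^{2a}\sgn f'(x_j).
\]
A cluster without real points has $\epsilon=1$.

For $V\in\cW_\R$ and $T\in\cT$ put $l=L(T)V$ and $r=R(T)V$. The Gram matrix $\Gamma(l)\in\cH_+$ is defined by $\tr S\Gamma(l)=\langle l,Sl\rangle$ for $S\in\cA$. Let $\mathcal O$ be the open set of $(V,T)$ at which $X\mapsto XV$ is injective on $\cZ$, $\Gamma(r)>0$, and $V\mapsto\Gamma(l)-\Gamma(r)$ is a submersion. The measure $\delta(\Gamma(l)-\Gamma(r))\,dV$ is always taken on $\mathcal O$.

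Let $\pi_V,\pi_l,\pi_r$ be the orthogonal projections onto $\cZ V$, $\cA l$ and $\cA r$. They commute with $\cZ$ and $\sC_\pm$, and the last two commute with $\cA$. Define
\[
\tilde K(X)=K(X)(1-\pi_V)+K'\pi_V,\qquad
\mathcal J=\det\big(\tilde L(T)-U\tilde R(T)\big),\qquad
\mathcal D=\E[\mathcal J\mid Ur=l].
\]

For $S>0$ in $\cA$ put
\begin{equation}\label{F}
F(S,T)=\max\big\{\tr\log K(T)^*\bp K(T):\ \bp=(P,Q)\in\cA^2,\ P,Q\ge0,\ P+Q=S\big\}-\tr\log S .
\end{equation}
For $S\in\cH_+$, concavity allows us to choose a maximiser in $\cH_+^2$. Put $\cM=K(T)^*\bp K(T)$ for this maximiser. It is positive definite when the spectrum of $T$ is small. Let $\E_{S,T}$ be the Gaussian average over $V\in\cW_\R$ with weight $e^{-N\langle V,\cM V\rangle/2}$. Finally, put
\[
\chi(S)=\prod_i\det S_i^{-(m_i+\theta)/2},\qquad
v=2^{-q_+}\vol\{g\in\cT:g^*g=1\},
\]
where the $S_i$ are the blocks of $S$.

\begin{proposition}\label{KR}
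Let the pencil lie outside a certain Lebesgue null set. For every bounded function $\varphi$ of the spectrum that is supported on small spectra,
\[
\E\sum_{\rm clusters}\epsilon\,\varphi=\int_\cT\varphi(T)\,\rho_N(T)\,dT,
\]
where, with a constant $a_N\to1$,
\begin{equation}\label{rho}
\rho_N(T)=\frac{a_Nd^{q_+/2}}v\int_{S\in1+\cH_+^0,\ S>0}\chi(S)^2e^{-NF(S,T)/2}\,
\E_{S,T}\big[\delta(\Gamma(l)-\Gamma(r))\,\mathcal D\big]\,dS .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Counting.} Put $M(T)=L(T)-UR(T)$, so that $M(T)V=l-Ur$. View $V$ as a matrix with $p$ columns. Suppose that the zeros of $f$ are simple. Then clusters correspond bijectively to full rank solutions of $M(T)V=0$, modulo the action $(V,T)\mapsto(gV,gTg^{-1})$ of the group $\cT^\times$. The columns of $V$ span the eigenvectors of the cluster.

At a solution write $\delta V=XV+V_\perp$ and $\delta T=[X,T]+X'$, with $X,X'\in\cT$ and $V_\perp\perp\cZ V$. The variation of $M(T)V$ is $(\tilde L(T)-U\tilde R(T))(V_\perp+X'V)$. The maps $X\mapsto XV$ and $X'\mapsto X'V$ distort volume by the same factor. So on each orbit $|\mathcal J|\,\delta(M(T)V)\,dV\,dT$ is the Haar measure $dg$.

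Triangularising $T$ shows that $\mathcal J$ is unchanged if $T$ is replaced in $\tilde K$ by the diagonal matrix $Z\in\cZ$ of its eigenvalues $z_j$. For real $z_0$, each replica contributes $f(z)/\det(z-T)$ evaluated at $z=z_j$. Hence $\mathcal J=\prod_j\big(f'(z_j)/\prod_{i\ne j}(z_j-z_i)\big)$, whose sign is $\epsilon$. For non-real $z_0$, $\mathcal J$ is a squared modulus.

\emph{Genericity.} We claim that for almost every pencil, almost surely the zeros are simple and all full rank solutions lie in $\mathcal O$. These properties are not affected by the normalisation. By Fubini's theorem we may fix $U$ and choose the coefficients of $L-UR$ and of $R$ independently at random, with densities.

The coefficients of $L-UR$ give simple zeros and determine the orbits of solutions and the spaces $\ker M(T)^*$. Given these, $r$ has a density in $\cW_\R$, so $\Gamma(r)>0$. Failure of submersion means that $M(T)^*Xl=0$ for some non-zero $X\in\cH_+$. The $\C^N$-components of the elements of $\ker M(T)^*$ span a subspace of bounded dimension. For large $N$ the components of $l=Ur$ are almost surely linearly independent modulo that subspace, which forces $X=0$.

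\emph{Integration over $U$.} Over $\mathcal O$ the map $(U,V,T)\mapsto l-Ur$ is a submersion at its zeros. By the coarea formula, $\mathcal J\,\delta(l-Ur)$ may therefore be integrated in either order. Absolute convergence holds because the number of clusters is bounded. The group acts transitively on each level set of $\Gamma$, so
\[
\E\,\delta(l-Ur)=\delta(\Gamma(l)-\Gamma(r))/\nu(\Gamma(r)),
\]
where $\nu(\Gamma)\,d\Gamma$ is the image of Lebesgue measure on $\cW_\R$. By scaling, $\nu(\Gamma)=\nu(1)\det\Gamma^{N/2}\chi(\Gamma)$, and $\chi(\Gamma)\,d\Gamma$ is the invariant measure on the positive cone of $\cH_+$. Consequently
\begin{equation}\label{wish}
\frac1{\nu(\Gamma)}=a_N\Big(\frac N{2\pi}\Big)^{Nm/2}\int_{S>0}\det S^{N/2}\chi(S)^2e^{-N\tr S\Gamma/2}\,dS
\end{equation}
for some constant $a_N$. Since $\int\nu(\Gamma)e^{-N\tr\Gamma/2}d\Gamma=(2\pi/N)^{Nm/2}$, this constant is the ratio of the integrals of $\det S^{N/2}e^{-N\tr S/2}$ against $\chi$ and against $\chi^2$. By Laplace's method $a_N\to1$.

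The normalised integrand of \eqref{wish} is a probability law for $S$, which transforms along an orbit by $S\mapsto(g^*)^{-1}Sg^{-1}$. For every $S>0$ we have $\int\delta((g^*)^{-1}S_\cZ g^{-1}-1)\,dg=v$. So inserting $v^{-1}\delta(S_\cZ-1)$ into \eqref{wish} counts each orbit once. The two choices of metric give the factor $d^{q_+/2}$. Finally, $\tr S\Gamma=\langle V,\cM V\rangle$ when $\Gamma(l)=\Gamma(r)=\Gamma$, and normalising this Gaussian weight gives \eqref{rho}.
\end{proof}

Next we compute $\mathcal D$. Fix a group element $U_0$ with $U_0r=l$. For $\mathcal K=\binom\cL\cR$ put $C=\pi_l(\cL-U_0\cR)$ and define, on $\cW\oplus\cA l$,
\[
\sB(\mathcal K,\Pi)=\begin{pmatrix}\cL^\sharp\Pi(1-\pi_l)\cL+\cR^\sharp(1-\Pi)(1-\pi_r)\cR&iC^\sharp\\ iC&0\end{pmatrix}.
\]

\begin{lemma}\label{cond}
With a constant $c_N'\sim(N/4\pi)^{n_-}$ and the same domain as in Lemma \ref{dual},
\begin{equation}\label{D}
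\mathcal D=c_N'\int_\Sigma dW\int d\Pi\ \qdet\sB\big(\tilde K(Z)_w,\Pi\big).
\end{equation}
\end{lemma}

\begin{proof}
We prove the identity with an arbitrary $\mathcal K$ in place of $\tilde K(Z)$. Conditionally, $U=U'U_0$ with $U'$ Haar distributed on the stabiliser $\prod G_{N-m_i}$ of $l$. Both sides are polynomial in $\mathcal K$ and are multiplied by $\det Y$ under $\mathcal K\mapsto\mathcal KY$. So we may assume that $C=\pi_l$. Then $\det(\cL-U\cR)$ is the determinant of the compression of $\cL-U'U_0\cR$ to $(\cA l)^\perp$. Likewise $\qdet\sB$ is the quaternion determinant of the compression of its upper left block. Now apply Lemma \ref{dual} on $(\cA l)^\perp$.
\end{proof}

\section{The limit of infinite matrix dimension}\label{S:inf}

From now on the spectrum of $T$ lies in a disk $|z|\le CN^{-1/2}$. The matrix $T$ itself may be large.

\subsection{The critical point}
For $\bp=(P,Q)\in\cA^2$ near $\bp_0$ and small $X,Y\in\cZ$ put
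\[
\cS(\bp;X,Y)=\tr\log\big[(K^*+YK'^*)\,\bp\,(K+K'X)\big]-\tr\log(P+Q).
\]
This function is holomorphic and bounded in a neighbourhood of fixed size. By \eqref{crit}, it vanishes at $(\bp_0;0,0)$ together with its gradient in $\bp$. The mixed derivative $\partial_s\partial_t\cS(\bp_0+s\ba+t\ba^*;sX,tX^*)$ at $s=t=0$ is the Hermitian form
\[
\cG(\ba,X)=\|\bp_0^{1/2}K'X\|_2^2+2\Re\tr(K^*\ba^*K'X)+\|A+B\|_2^2-\|\Phi(\ba)+K^*\bp_0K'X\|_2^2 .
\]
We use the unimodular coordinates $\ba=\bp_0S+(\mu,-\mu)$, in which $S=A+B$. Put
\[
\cQ_1(\mu)=\|\Psi(\mu)\|_2^2,\qquad
\cQ_2(S)=\max_\mu\cG(\ba,0)=\|S\|_2^2-\min_{A+B=S}\|\Phi(\ba)\|_2^2 .
\]
Let $\Delta$ be the product of the determinants of $\cQ_1$ on $\cA$ and $\cQ_2$ on $\cA^0$. Let $\Delta_\pm$ be the same product on $\cH_\pm$ and $\cH_\pm^0$.

\begin{lemma}\label{hess}
(i) We have $\cQ_1\ge c$ on $\cA$ and $\cQ_2\ge c$ on $\cA^0$. The function $\phi$ is well defined near $z_0$, has bounded derivatives, and $c\le\sigma\le C$.

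(ii) The second order Taylor polynomial of $\cS(\bp_0+\ba;X,Y)$ has a unique stationary point in $\ba$ subject to $A+B\in\cA^0$. Its value there is
\[
\lambda(X)+\overline{\lambda(Y^*)}+\sigma\Tr XY,\qquad\lambda(X)=\Tr(\gamma_1X+\gamma_2X^2),
\]
where $\gamma_1,\gamma_2$ are bounded central elements of $\cT$. The stationary value of $\cG(\cdot,X)$ on the same space is $\sigma\Tr X^*X$.

(iii) $\Delta=\Delta_+\Delta_-$ and $q=q_++q_-$.
\end{lemma}

\begin{proof}
The bound on $\cQ_1$ is in \eqref{nondeg}. By \eqref{crit}, $\bp_0^{1/2}K$ is an isometry and $\|\bp_0^{1/2}SK\|_2=\|S\|_2$. Therefore
\begin{equation}\label{square}
\cG(\bp_0S,X)=\min_Y\|\bp_0^{1/2}(SK+K'X-KY)\|_2^2\ge c(\|S\|_2^2+\|X\|_2^2),\qquad S\in\cA^0 .
\end{equation}
Taking $X=0$ gives the bound on $\cQ_2$. So the Hessian in $\ba$ has a bounded inverse on $\{A+B\in\cA^0\}$. Apply this to a single replica. The implicit function theorem and the scale invariance of $\cS$ give the branch of critical points, and hence $\phi$.

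The terms of the Taylor polynomial that are linear in $\ba$ involve only its components in $\cA_d\otimes\cZ$, and the Hessian does not couple these to the others. On these components every term is the corresponding term for one replica, or its conjugate, tensored with $\Tr$. For one replica the stationary value is the Taylor polynomial of $\phi$. This proves the first formula of (ii). The second is its $XY$ term, because $\cG$ is the corresponding mixed derivative. Thus $\sigma\Tr X^*X=\min_{S\in\cA^0}\max_\mu\cG$, and \eqref{square} gives $\sigma\ge c$.

For (iii), consider the linear isometric involution $X\mapsto\sC_+X^*\sC_+^{-1}$ of $\cA$. It preserves $\cZ$, $\cQ_1$ and $\cQ_2$. Its eigenspaces are $\cH_+\otimes\C$ and $(\cH_-\otimes\C)\varepsilon$. Right multiplication by the unitary $\varepsilon\in\cZ$ also preserves $\cZ$, $\cQ_1$ and $\cQ_2$. The claim follows.
\end{proof}

\noindent\textbf{Remark.} The proof of (i) tolerates a small error in the last identity of \eqref{crit}. So an approximate critical point that satisfies the other conditions of regularity is close to an exact one. In particular, regularity persists under small changes of the pencil.

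\subsection{The integral over the positive cone}
For $S$ near $1$ and small $T$, the function maximised in \eqref{F} has a critical point near $\bp_0$, because $\cQ_1>0$. By concavity this is the maximum. Note that $\lambda(T)$ is real for $T\in\cT$. For $S\in1+\cH_+^0$, Lemma \ref{hess} gives
\begin{equation}\label{Floc}
F(S,T)=2\lambda(T)+\sigma\Tr T^*T+\tfrac12\cQ_2\big(S-1-s(T)\big)+O(\|S-1\|^3+\|T\|^3),
\end{equation}
where $s:\cT\to\cH_+^0$ is a bounded linear map.

We also need to conjugate $T$ to a small matrix. For fixed $\delta_0>0$ and large $N$, let $g\in\cT$ be the positive square root of $\sum_{j\ge0}\delta_0^{-2j}T^{*j}T^j$. Then $T^*g^2T\le\delta_0^2g^2$. Estimating the powers of $T$ in Schur form, we get
\begin{equation}\label{rota}
\|gTg^{-1}\|\le\delta_0,\qquad1\le g\le C(1+\|T\|/\delta_0)^p .
\end{equation}

\begin{lemma}\label{global}
There is $\delta>0$ such that the following holds for positive $S\in1+\cH_+^0$, with $D=\|S-1\|_2+\|T\|_2$:
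\[
F(S,T)-2\lambda(T)\ge\begin{cases}cD^2,&D\le\delta,\\ c\log(2+\|T\|+\|S^{-1}\|),&D>\delta.\end{cases}
\]
\end{lemma}

\begin{proof}
Write $\hat F=F-2\lambda(T)$. By \eqref{Floc}, $c_1D^2\le\hat F\le C_1D^2$ for $D\le\delta$, if $\delta$ is small. The function $\hat F$ is invariant under $(S,T)\mapsto((g^*)^{-1}Sg^{-1},gTg^{-1})$ for $g\in\cT^\times$. Extend $D$ by this invariance to all positive $S\in\cH_+$, and fix $T$.

The function $F$ is convex along the geodesics $S=g_0^*e^{2tH}g_0$ of the positive cone. Indeed,
\[
F(g^*g,T)=\max_{0\le\Pi\le1}\tr\log\big(K(T)^*g^*(\Pi,1-\Pi)gK(T)\big)-\log|\det g|^2,\qquad g\in\cA^\times .
\]
By the Cauchy--Binet formula each function under the maximum is plurisubharmonic in $g$. For $g=e^{tH}g_0$ with $t\in\C$, the left side is therefore subharmonic in $t$. It depends only on $\Re t$, so it is convex.

Choose $\delta'<\delta$ with $C_1\delta'^2\le c_1\delta^2/2$, and let $\mathcal C=\{S:D\le\delta'\}$. By \eqref{rota}, $\mathcal C$ is not empty, and every point with $D\le\delta$ is within a bounded geodesic distance $\ell_0$ of $\mathcal C$.

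Let $D(S)>\delta$. Let $S_0$ be a nearest point of $\mathcal C$, at distance $\ell$ from $S$. The geodesic from $S_0$ to $S$ meets $\{D=\delta\}$ at a distance at most $\min(\ell,\ell_0)$ from $S_0$. By then $\hat F$ has increased from a non-negative value by at least $c_1\delta^2/2$. Convexity gives $\hat F(S)\ge c\max(1,\ell)$.

Finally, $S$ lies between $g^*g/(2e^\ell)$ and $2e^\ell g^*g$ for some $g\in\cT^\times$ with $\|gTg^{-1}\|\le1$. Projecting onto $\cZ$ and using $S_\cZ=1$ gives $\|g^{\pm1}\|^2\le2e^\ell$. Hence $\|T\|+\|S^{-1}\|\le Ce^{2\ell}$.
\end{proof}

Call $V$ \emph{typical} if $|\langle V,YV\rangle-\tr Y|\le N^{-1/3}$ for every product $Y$ of at most ten factors taken from $L,R,L',R'$, their adjoints, and the matrix units of $\cA$.

\begin{lemma}\label{gauss}
Let $S\in1+\cH_+^0$ be positive. Then
\[
\E_{S,T}\,\delta(\Gamma(l)-\Gamma(r))\le CN^{n_+/2}(1+\|T\|)^C .
\]
If $D\le N^{-2/5}$, the typical vectors contribute $(1+o(1))(N/4\pi)^{n_+/2}(\det\cQ_1|_{\cH_+})^{-1/2}$ to this average, and the others contribute at most $e^{-N^{1/7}}$.
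\end{lemma}

\begin{proof}
Put $\Psi_T(X)=K(T)^*(X,-X)K(T)$. The characteristic function of $\Gamma(l)-\Gamma(r)$ at $X\in\cH_+$ is
\[
\det\big(1-2iN^{-1}\cM^{-1/2}\Psi_T(X)\cM^{-1/2}\big)^{-1/2}.
\]
For small $T$, \eqref{nondeg} and the bound $\|\Psi_T(X)\|\le C\|X\|$ show that $\Psi_T(X)$ has at least $cN$ singular values above $c\|X\|$. For general $T$, \eqref{rota} gives the same with $c\|X\|(1+\|T\|)^{-C}$. Also $\|\cM\|\le C(1+\|T\|)^2$, since $\tr S=m$. So the modulus of the characteristic function is at most
\[
\big(1+cN^{-2}\|X\|^2(1+\|T\|)^{-C}\big)^{-cN}.
\]
By Fourier inversion, $\Gamma(l)-\Gamma(r)$ has a continuous density obeying the stated bound. By Fatou's lemma its value at zero dominates the integral over $\mathcal O$.

Now let $D\le N^{-2/5}$. Then $\cM=1+O(N^{-2/5})$, and $\tr\cM^{-1}\Psi_T(X)=0$ because the maximiser is interior. At $\sqrt NX$ the characteristic function is $e^{-\cQ_1(X)}+o(1)$, and it has an integrable majorant. This gives the stated asymptotics for the density at zero.

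Let $Y$ be bounded and Hermitian. Without changing $\langle V,YV\rangle$ or $\tr\cM^{-1}Y$, we may assume that $Y$ commutes with $\sC_+$. Multiply the Gaussian law by $\exp\big(\pm\sqrt N(\langle V,YV\rangle-\tr\cM^{-1}Y)\big)$. The result is a Gaussian measure of bounded mass, to which the same density bound applies. So deviations larger than $N^{-1/3}/2$ contribute at most $N^Ce^{-cN^{1/6}}$ to the density, uniformly near zero. The typical vectors form a compact subset of $\mathcal O$ by \eqref{crit} and \eqref{nondeg}, and there the coarea formula applies. A continuous cutoff to this set completes the proof.
\end{proof}

\subsection{The integral over the compact space}
For $t\in\cT$ with eigenvalue matrix $Z_t\in\cZ$, put
\[
\mathcal I(t)=\int_{\Sigma_0}\exp\big(\tfrac12\Tr Z_tW^{-1}Z_t^\sharp W\big)\,dW .
\]

\begin{lemma}\label{compact}
Uniformly in $(V,T)\in\mathcal O$ with $\Gamma(l)=\Gamma(r)$,
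\[
\mathcal D=\Big(\frac{Nd}{4\pi}\Big)^{q_-/2}\Delta_-^{-1/2}e^{N\lambda(T)}\Big(\Xi_0\,\mathcal I(\sqrt{N\sigma}\,T)+o(1)\Big),
\]
where $\Xi_0=\big(\det\sB(\tilde K(0),P_0)\big)^{1/2}$ is non-negative and bounded.
\end{lemma}

\begin{proof}
\emph{Localisation.} Put $\boldsymbol\Pi=(\Pi,1-\Pi)$ and
\[
Y_1=\boldsymbol\Pi^{1/2}wK,\qquad Y_2=\boldsymbol\Pi^{1/2}(w^\sharp)^*K,\qquad Y=Y_2^*Y_1 .
\]
Up to unitary factors, the operator $\sB$ in \eqref{D} differs from $Y\oplus1$ by an operator of bounded norm and of trace norm $O(\sqrt N)$. On bounded intervals $\log s\le(s-1)-c(s-1)^2$. The sum of the right side over the singular values is Lipschitz in the trace norm.

By \eqref{crit}, $\|Y_1\|_2^2=\|Y_2\|_2^2=m$ for all $w$ and $\Pi$. Write $Y=O|Y|$ with $O$ unitary. Then $\tr|Y|=m-\frac12\|Y_1-Y_2O\|_2^2$, so
\[
N^{-1}\log|\det\sB|\le-\tfrac12\|Y_1-Y_2O\|_2^2-c\,\||Y|-1\|_2^2+O(N^{-1/2}).
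\]
Suppose that both norms on the right are small. The identity
\[
\Psi(w^*\Pi w-P_0)=Y_1^*Y_1-1=(Y_1-Y_2O)^*Y_1+|Y|-1
\]
and \eqref{nondeg} show that $w^*\Pi w$ is close to $P_0$. In particular $\boldsymbol\Pi\ge c$. Since $Y_1-Y_2O=\boldsymbol\Pi^{1/2}(w^\sharp)^*(WK-KO)$, \eqref{nondeg} shows that $W$ is close to $\cZ$, and hence to $\Sigma_0$.

Note that $N\lambda(T)=O(\sqrt N)$. So, at the cost of an exponentially small error, we may restrict \eqref{D} to
\[
w=e^{iS/2}u,\qquad\Pi=P_0+\mu,
\]
where $u\in\cZ$ is unitary and $S\in\cH_-^0$, $\mu\in\cH_-$ are smaller than a fixed small constant. In these coordinates $dW=d^{q_-/2}(1+O(\|S\|))\,dW_0\,dS$, with $W_0=u^\sharp u\in\Sigma_0$.

\emph{The local integral.} Put $\bp=e^{iS/2}\boldsymbol\Pi e^{iS/2}$ and define $\Xi$ by
\[
\qdet\sB=\Xi\,\exp\big(\tfrac N2\cS(\bp;Z_u,Z_u^\sharp)\big).
\]
The exponential is $\qdet(K(Z)_w^\sharp\boldsymbol\Pi K(Z)_w)$. So $\Xi^2$ is the determinant of the identity plus an operator of bounded rank and norm. Thus $\Xi$ is bounded and holomorphic in $(S,\mu,Z_u)$ in a fixed complex neighbourhood of zero. By Cauchy's estimates,
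\[
\Xi=\Xi(0)+O(\|S\|+\|\mu\|+\|Z\|).
\]
At zero, $C^\sharp=C^*$ and the upper left block $B_0$ of $\sB$ is non-negative. By a Schur complement, $\qdet\sB$ is the limit as $t\downarrow0$ of a power of $t$ times $\qdet(B_0+C^*C/t)$. So it is non-negative, and $\Xi(0)=\Xi_0$.

To first order, $\bp-\bp_0=(\mu,-\mu)+i\ba_S$, where $\ba_S$ is the Hermitian part of $\bp_0S$. At $Z=0$ the quadratic part of $2\cS$ has real part $-\cQ_1(\mu)-\cG(\ba_S,0)$. This is negative definite, since $\cG(\ba_S,0)\ge\cG(\bp_0S,0)\ge c\|S\|_2^2$. Laplace's method therefore applies. Integrating over $\mu$ and then over $S$ gives $(4\pi/N)^{n_--q_-/2}\Delta_-^{-1/2}$, times the exponential of $N/2$ times the stationary value.

The stationary point in Lemma \ref{hess}(ii) is unique, so it is self-dual when $Y=X^\sharp$. The stationary value is therefore
\[
2\lambda(T)+\sigma\Tr Z_uZ_u^\sharp=2\lambda(T)+\sigma\Tr ZW_0^{-1}Z^\sharp W_0 .
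\]
Multiplying by $c_N'd^{q_-/2}$ and integrating over $W_0$ proves the lemma.
\end{proof}

\begin{lemma}\label{mixed}
If $V$ is typical, $\|T\|\le N^{-2/5}$ and $\Gamma(l)=\Gamma(r)$, then $\Xi_0^2=(\sigma/d)^q\Delta+o(1)$.
\end{lemma}

\begin{proof}
Give $\cA$ the inner product $\langle Al,Bl\rangle=\langle Ar,Br\rangle$. It is asymptotically the usual one. For $\psi\in\cW$ put $\xi=(\xi_L,\xi_R)=\tilde K(0)\psi$, and define $\alpha,\beta\in\cA$ by $\pi_l\xi_L=\alpha l$ and $\pi_r\xi_R=\beta r$. As $\dim\cA$ is even, $\Xi_0^2$ is the determinant of the Hermitian form
\[
\langle\xi,\bp_0\xi\rangle-\langle\alpha,P_0\alpha\rangle-\langle\beta,Q_0\beta\rangle+2\Re\langle\mu,\alpha-\beta\rangle
\]
in $(\psi,\mu)\in\cW\oplus\cA$. The following form in $(\psi,\ba)$ has the same determinant:
\begin{equation}\label{form}
\langle\xi,\bp_0\xi\rangle+2\Re\langle\ba K(T)V,\xi\rangle+\langle A+B,A+B\rangle .
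\end{equation}
Indeed, put $\ba=\bp_0S+(\mu,-\mu)$ and eliminate $S$ by a Schur complement. The result differs from the previous form by $\langle\alpha-\beta,P_0Q_0(\alpha-\beta)\rangle$, and this term is absorbed by a shift of $\mu$.

Now write $\psi=\psi_\perp+XV$ with $X\in\cZ$ and $\psi_\perp\perp\cZ V$. Then $\xi=K\psi_\perp+K'XV$, and the part of \eqref{form} that is quadratic in $\psi_\perp$ is $\|\psi_\perp\|^2$. Eliminating $\psi_\perp$ leaves a form in the boundedly many variables $(\ba,X)$. Its coefficients depend on $V$ only through the quantities in the definition of a typical vector. Replace these by traces and $T$ by zero. With an error $o(1)$ the form becomes
\[
\cG(\ba,X)+\|S_\cZ+X'\|_2^2,
\]
and the norm $\|XV\|$ becomes $\|X\|_2$. The last term comes from $\|\pi_V(\Phi(\ba)+K^*\bp_0K'X)V\|^2$, and $X'\in\cZ$ depends linearly on $X$.

By \eqref{crit}, $\cG$ does not depend on $S_\cZ$. So the variable $S_\cZ$ contributes the factor $1$. The variables $\mu$ and $S-S_\cZ$ contribute $\Delta$. By Lemma \ref{hess}(ii), the remaining Schur complement is $\sigma\Tr X^*X=(\sigma/d)\|X\|_2^2$, which contributes $(\sigma/d)^q$.
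\end{proof}

\subsection{Universality}

\begin{proposition}\label{univ}
Let
\[
\rho_\infty(t)=v^{-1}(4\pi)^{-q/2}e^{-\frac12\Tr t^*t}\,\mathcal I(t).
\]
For each $n$, uniformly over $\kappa$-regular pencils and over $t\in\cT$ with spectrum in a fixed disk,
\[
(1+\|t\|)^n\,\Big|(N\sigma)^{-q/2}\rho_N\big(t/\sqrt{N\sigma}\big)-\rho_\infty(t)\Big|\to0 .
\]
\end{proposition}

\begin{proof}
Insert Lemma \ref{compact} into \eqref{rho}. The factor $e^{N\lambda(T)}$ cancels. The domain of $S$ is bounded and $\chi(S)\le C\|S^{-1}\|^C$. So Lemmas \ref{global} and \ref{gauss} show that the region $D>N^{-2/5}$ contributes $o((1+\|t\|)^{-n})$. So do the vectors that are not typical.

On the rest, use \eqref{Floc}, whose remainder is $o(1/N)$, and Lemmas \ref{gauss} and \ref{mixed}. The integral over $S$ is Gaussian. The prefactor of $e^{-\frac12\Tr t^*t}(\mathcal I(t)+o(1))$ is
\[
\frac1v\Big(\frac{Nd}{4\pi}\Big)^{q_+/2}\Delta_+^{-1/2}\cdot\Big(\frac{Nd}{4\pi}\Big)^{q_-/2}\Delta_-^{-1/2}\cdot\Big(\frac\sigma d\Big)^{q/2}\Delta^{1/2}.
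\]
By Lemma \ref{hess}(iii) it equals $v^{-1}(N\sigma/4\pi)^{q/2}$.
\end{proof}

The function $\rho_\infty$ depends only on $\F$, $\D$ and $k$. In particular it does not depend on $d$.

\begin{theorem}\label{main}
Fix $\F$, $d_1,\dots,d_s$ and $\kappa$. For a sequence $N\to\infty$ let pencils and $\kappa$-regular points $z_0$ be given, the points being all real or all non-real. Then the process $\xi_N$ of \eqref{limit} converges to $\Gin_\D$ in distribution, together with all joint moments of compactly supported continuous linear statistics.

If $\D\ne\R$, the correlation functions converge in $L^\infty_{\rm loc}$ to \eqref{ginC} or \eqref{ginH}. If $\D=\R$, the real and the non-real points converge jointly to the real and the non-real points of $\Gin_\R$, and \eqref{sqrt} holds.
\end{theorem}

\begin{proof}
\emph{Step 1: signed densities.} By the Schur decomposition over $\D$, the image of $(1+\|t\|)^{-n}dt$ under passage to the spectrum has a locally bounded density when $n$ is large. So for the pencils of Proposition \ref{KR}, the signed densities of rescaled clusters converge locally uniformly to limits that do not depend on the model.

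Suppose $\D=\R$, and let $\cN(I)$ be the number of real points of $\xi_N$ in an interval $I$. The signs of $f'$ alternate. So the sum of $\epsilon$ over all sets of $2k$ real points in $I$ is $\binom{\lfloor\cN(I)/2\rfloor}k$, as one sees by expanding $\prod(1+t\sgn f'(x_j))$. Hence all moments of $\cN(I)$ are bounded. The case $k=1$ also shows that a disk of radius $h$ centred on the real line contains two points with probability $O(h^2)$.

These conclusions extend to the exceptional pencils. For fixed $N$, approximate such a pencil by non-exceptional ones. Regularity persists and $\sigma$ converges. The zeros converge by Hurwitz's theorem, and there are at most $dN$ of them. When $\D=\R$, the $O(h^2)$ bound shows that the real zeros in the window are almost surely simple. They therefore stay real under the approximation and keep their signs.

\emph{Step 2: the cases $\D=\C$ and $\D=\HH$.} Here $\epsilon=1$, so Step 1 gives model-independent limits of all correlation functions. To identify them we use the Ginibre ensemble over $\F$. Its eigenvalues are distributed as those of $UA$, where $A$ is the independent matrix of its singular values. By Theorem \ref{examples}(c), whose proof uses only Lemma \ref{hess}, there are events for $A$ of probability tending to one on which $z_0=1/2$ and $z_0=i/2$ are regular and $\sigma\to1$. Conditioned on these events, the process still converges in distribution to $\Gin_\D$, and its moments are bounded. So the limits are the correlation functions of $\Gin_\D$. Since they determine the process, convergence in distribution follows.

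\emph{Step 3: the case $\D=\R$.} By Step 1 the real and non-real parts of $\xi_N$ are tight and have bounded moments. Consider a subsequential limit. Its real part is simple, and its non-real part has no points on the real line. Let $s(x)=\pm1$ change sign exactly at the real points. Below, all arguments of $s$ avoid the countable set of points that are charged with positive probability.

Let $X$ be $1$ or a sum of a compactly supported test function over tuples of distinct points in the upper half-plane. At finite $N$, the sign of $f$ jumps by $2\sgn f'$ at each real zero. So for $x_1<\dots<x_{2a+1}$, Step 1 shows that
\begin{equation}\label{spin}
\E\Big[X\prod_{i=1}^{2a}\big(s(x_{i+1})-s(x_i)\big)\Big]
\end{equation}
is the same for all limits and all models.

For $k=1$ we have $q=4$, $q_+=3$ and $\vol O(2)=2\vol\Sigma_0$. Therefore
\[
\rho_\infty(t)=(2\pi)^{-2}e^{-\frac12\Tr t^Tt+\det t}\quad\text{on }M_2(\R).
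\]
A standard Gaussian $2\times2$ matrix has real eigenvalues $x<y$ with density $(y-x)e^{-(x^2+y^2)/2}/(2\sqrt{2\pi})$. Multiplying by $e^{xy}$, we find for $x<y$ that
\[
\E[ds(x)\,ds(y)]=-\sqrt{2/\pi}\,(y-x)e^{-(y-x)^2/2}\,dx\,dy=\partial_x\partial_y\erfc\frac{y-x}{\sqrt2}\;dx\,dy .
\]
Thus \eqref{spin} with $a=1$ and $X=1$ says that $\E[s(x)s(y)]-\erfc((y-x)/\sqrt2)$ is additive over adjacent intervals. It therefore equals $u(x)-u(y)$ for a bounded function $u$.

Choose $y_n\to\infty$ with $y_{n+1}-y_n\to\infty$ such that $u(y_n)$ converges. Then $\E[s(y_n)s(y_{n'})]\to0$ as $n\ne n'$ tend to infinity. The variables $s(y_n)$ are asymptotically orthonormal, so they tend to zero weakly in $L^2$. Given two limits, the same sequence can be chosen for both.

Put $x_{2a+1}=y_n$ in \eqref{spin} and let $n\to\infty$. The term containing $s(y_n)$ disappears. Expanding the rest and using $s^2=1$ gives $\E[Xs(x_1)\cdots s(x_{2a})]$ plus averages with a smaller even number of signs. By induction on $a$, all these averages are the same for the two limits.

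The number of real points in an interval is the increasing limit of $\sum\frac12(1-s(x_i)s(x_{i+1}))$ over nested partitions. So all limits have the same joint moments. As in Step 2, one of them is $\Gin_\R$, which is determined by its moments. This proves the convergence.

Finally, the sequence of models and points was arbitrary. So the mean number of real zeros in $[x,x+(N\sigma(x))^{-1/2}]$ tends to $1/\sqrt{2\pi}$ uniformly in $x\in I$. Since $\sigma$ is Lipschitz, summing over consecutive intervals gives \eqref{sqrt}.
\end{proof}

\section{Truncations, sums and the single ring}\label{S:last}

We return to the notation of Section \ref{S:main}, with one Haar matrix.

\begin{theorem}\label{examples}
Under the assumptions in (a), (b) or (c) of Section \ref{S:ex}, the point $z_0$ is $\kappa$-regular for large $N$, with $\kappa$ independent of $N$. Hence the eigenvalues satisfy \eqref{limit}. In case (c), if $\nu$ is the singular value law of the Ginibre ensemble, then $\sigma\to1$.
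\end{theorem}

\begin{proof}
We use two facts. First, if $Y$ is bounded, then $\inf_{Y'}\big\|\binom{Y_1}{Y_2}-\binom1YY'\big\|_2$ is comparable to $\|Y_2-YY_1\|_2$. Second, the matrix
\[
P(a,\eta)=\begin{pmatrix}|a|^2+\eta^2&\bar a\\a&1\end{pmatrix}
\quad\text{satisfies}\quad
\binom1Y^{\!*}P(a,\eta)\binom1Y=|Y+a|^2+\eta^2 .
\]
Below, $z$ stands for $z_0$ or $\bar z_0$, $S$ is the test matrix in (R2) and (R3), and $x=0$ when $z\ne z_0$. We check that $S$ and $x$ are bounded by a constant times the left sides of those conditions.

(a) Let $E$ be the projection onto the first $\alpha N$ coordinates and take
\[
L(z)=\begin{pmatrix}1&0\\X-z&0\end{pmatrix},\qquad R=\begin{pmatrix}0&E\\0&1-E\end{pmatrix}.
\]
Then $f$ is, up to sign, the characteristic polynomial of the corner of $U^*XU$. Since $L$ and $R$ act on different columns, each condition splits into an $L$-part and an $R$-part.

In (R2) the $R$-part controls $S_{11}$ and $S_{22}$. What remains of the $L$-part is $S_{12}(X-z_0)+S_{21}(X-z)^*$, which controls $S_{12}$ and $S_{21}$ by independence. In (R3) the $R$-part controls $S_{12}$ and $S_{21}$. What remains of the $L$-part is $S_{22}(X-z_0)-x-S_{11}(X-z)$. This controls $S_{11}-S_{22}$ and $x-S_{11}(z-z_0)$, as required.

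For (R1) take $P=P(z_0-b,\eta)$, and define $Q$ by
\[
P+Q=\diag\Big(\frac{|z_0-b|^2+\eta^2}{1-\alpha},\ \frac1\alpha\Big).
\]
Then $\det Q=\eta^2$ and $Q>0$. The derivatives of $\cS$ in $Q$ vanish identically. The derivatives in $P$ vanish by \eqref{trunc} and the identity $\tr(HH^{-1})=1$. Up to a constant, the critical value is
\[
\phi=\tr\log H^{-1}-(1-\alpha)\log(|z_0-b|^2+\eta^2).
\]

If $X$ is unitary and $|z_0|^2<\alpha$, take $b=z_0/\alpha$ and $\eta^2=(1-\alpha)(\alpha-|z_0|^2)/\alpha^2$. Then $H^{-1}=\alpha^{-1}|1-\bar z_0X|^2$, and \eqref{trunc} holds in the limit of uniform eigenangles. The Remark after Lemma \ref{hess} supplies an exact solution for large $N$. In the limit $\phi=-(1-\alpha)\log(1-|z_0|^2)$ up to a constant, which gives the value of $\sigma$ stated in Section \ref{S:ex}.

(b) Take
\[
L(z)=\begin{pmatrix}1&0\\z-A&0\end{pmatrix},\qquad R=\begin{pmatrix}0&1\\0&B\end{pmatrix},
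\]
so that $f=\pm\det(z-A-UBU^*)$. The $R$-part of (R2) controls $S$, because $1,B,B^*,B^*B$ are independent. The $R$-part of (R3) is $S_{21}+(S_{22}-S_{11})B-S_{12}B^2$, which controls the distance from $S$ to the scalars. For scalar $S$ the $L$-part is $x+S(z_0-z)$. This proves (R3).

For $P=P(b_1-z_0,\eta_1)/\eta_1$ and $Q=P(-b_2,\eta_2)/\eta_2$, the function $\cS$ equals \eqref{sum}. These are all pairs of determinant one. The remaining directions are the common scaling, under which $\cS$ is invariant, and $(tP,t^{-1}Q)$. In the latter, $\det(tP+t^{-1}Q)=t^2+t^{-2}+\mathrm{const}$, so $t=1$ is stationary. This gives (R1).

(c) Take $d=1$, $L(z)=z$ and $R=A$. The ring is not empty, so $\nu$ is not a point mass. Conditions (R2) and (R3) follow from this and from $z_0\ne0$. With $P=t/(|z_0|^2+t)$ and $Q=1-P$, the critical point equations reduce to
\[
\tr(A^*A+t)^{-1}=(|z_0|^2+t)^{-1}.
\]
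By \eqref{ring}, the limit of the difference of the two sides is positive for small $t$ and negative for large $t$. So for large $N$ there is a root in a fixed compact subset of $(0,\infty)$, and (R1) holds.

At the critical point $\partial_z\phi=P/z$, so $\sigma=dP/d|z|^2$. For the Ginibre ensemble the limit $g(t)$ of $\tr(A^*A+t)^{-1}$ satisfies the Marchenko--Pastur equation $tg^2+tg=1$. Then $|z|^2=1/g-t=tg=P$. The critical point is non-degenerate and the traces converge together with their derivatives, so $\sigma\to1$.
\end{proof}

\end{document}
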